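\documentclass[11pt]{article}
\usepackage{amsfonts,amssymb,amsmath}
\usepackage[english]{babel}

\newcommand{\bP}{{\bf P}}
\newcommand{\bbZ}{\mathbb Z}
\newcommand{\bbE}{\mathbb E}
\newcommand{\bbP}{\mathbb P}
\newcommand{\LIS}{\mathop{\rm LIS}\nolimits}
\newcommand{\sgn}{\mathop{\rm sgn}\nolimits}

\newtheorem{theo}{Theorem}[section]
\newtheorem{pr}{Proposition}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{defn}{Definition}[section]
\numberwithin{equation}{section}

\newcommand{\epreuve}{\hspace{\fill}$\bigtriangleup$\par\medskip}
\newcommand{\NB}{{\par\medskip\noindent{\bf Remark~:~}}}

\begin{document}

\title{{\bf Absence of freezing for directed polymers with weakly dependent random charges}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $S$ be a random walk with steps in $\{0,1\}$ and $\omega=(\omega_i)_{i\geq 1}$ a stationary sequence of centered charges. The charged polymer of Derrida, Griffiths and Higgs (1992) is the law of $S$ weighted, for fixed $\omega$, by $e^{-\beta H_n}$, where
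$$H_n=\sum_{x\in\bbZ}\Big(\sum_{i=1}^n\omega_i{\bf 1}_{\{S_i=x\}}\Big)^2 .$$
It was conjectured to freeze at low temperature. Under a weak dependence assumption on $\omega$, we prove that it does not: the excess free energy is positive and the polymer is ballistic for every $\beta$. For independent $\pm1$ charges, the excess free energy and the speed are both $\exp(-\Theta(\beta^{2/3}))$ as $\beta\to\infty$. This exponent comes from a sharp estimate on occupation times along moving levels. The same estimate shows that the longest weakly increasing subsequence of an $n$-step simple random walk has length of order $\sqrt n\,(\log n)^{3/2}$, which answers a question of Angel, Balka and Peres (2017) for this walk.
\end{abstract}

\section{Introduction}

Let $S=(S_k)_{k\geq 0}$ be a $\bbZ$-random walk started at $0$ and $\omega=(\omega_i)_{i\geq 1}$ a sequence of real random variables, independent of $S$. We view $S_i$ as the position of the $i$-th monomer of a chain and $\omega_i$ as its charge. The energy of the chain is
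$$H_n=\sum_{x\in\bbZ}\Big(\sum_{i=1}^n\omega_i{\bf 1}_{\{S_i=x\}}\Big)^2 .$$
Up to a factor $2$ and a term that does not depend on $S$, this is the sum of $\omega_i\omega_j$ over the pairs of monomers that share a site. The quenched charged polymer at inverse temperature $\beta$, introduced by Kantor and Kardar (1991), is obtained by fixing $\omega$ and weighting the law of $S$ by $e^{-\beta H_n}$.

At $\beta=0$, Chen and Khoshnevisan (2009) related the fluctuations of the energy to the random walk in random scenery of Kesten and Spitzer (1979) and Borodin (1979). Kesten and Spitzer's theorem was extended to dependent sceneries by P\`ene (2006), Dombry and Guillotin-Plantard (2009), and Guillotin-Plantard and Prieur (2010). The last two authors give the understanding of polymers with correlated charges as one of their motivations. For $\beta>0$, the annealed polymer was analysed by Caravenna {\it et al.} (2016) and Berger {\it et al.} (2018). Much less is known about the quenched one.

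Derrida, Griffiths and Higgs (1992) proposed the directed version, in which the steps of $S$ are uniform on $\{0,1\}$, as the simplest quenched model; see also Derrida and Higgs (1994). For neutral charges they predicted a {\it freezing transition}. Beyond a finite value $\beta_c$, the excess free energy $f(\beta)$ would vanish, and the length of the chain would be of order $n^{\nu(\beta)}$ with $\nu(\beta)<1$. It is known that $f(\beta)>0$ for small $\beta$. Poisat (2025) obtained a variational formula for the free energy and gave detailed proofs of the estimates that point towards the transition. To our knowledge its existence has remained open, even for independent $\pm1$ charges.

We show that there is no such transition. This holds for all bounded ergodic charges that satisfy Donsker's theorem with a diffusive first moment, in particular for bounded charges under the dependence condition of Guillotin-Plantard and Prieur (2010). It also holds for independent charges with moments of all orders. For independent $\pm1$ charges we find the low temperature behaviour:
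$$\log\frac1{f(\beta)}\asymp\beta^{2/3}\qquad(\beta\to\infty).$$

The exponent is determined by a question on the charge walk $Q_k=\omega_1+\dots+\omega_k$: how long can a subsequence of $Q$ be, given its total variation? The monotone case has its own history. Angel, Balka and Peres (2017) proved that the longest weakly increasing subsequence of the simple random walk has expected length between $c\sqrt n\log n$ and $n^{1/2+o(1)}$, and asked whether the correction to $\sqrt n$ is at most a power of $\log n$. Simulations of walks with finite variance suggested the order $\sqrt n\log n$ (Mendon\c ca (2017), Mendon\c ca {\it et al.} (2020)). We prove that for the simple random walk the order is $\sqrt n(\log n)^{3/2}$.

Two earlier ideas enter the proofs. The absence of freezing rests on the fact that all scales of excursions contribute equally, which is also the source of the logarithm in the lower bound of Angel, Balka and Peres. The exponent $3/2$ is twice the exponent $3/4$ in the matching theorem of Leighton and Shor (1989), and we borrow from that theorem the approximation of a curve by polygons whose slopes form a martingale; see Talagrand (2014), and Ding and Wirth (2023) for its use in the random field Ising model. In our problem there is no fixed random field in which the curves are drawn, since the clock of a curve is its own local time. The comparison estimate of Proposition \ref{stab} and the controlled branching process of Section \ref{lower} take the place of such a field.

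Section \ref{def} gives the assumptions on the charges, and Section \ref{res} the model and the three theorems. Section \ref{time} contains two properties of occupation times. Examples of charges are listed in Section \ref{examples}, and the theorems are proved in Section \ref{proofs}.

\section{Weak dependence conditions}\label{def}

Throughout, $\omega$ is a stationary ergodic sequence of centered square integrable random variables. Its law is $\bbP$, and $Q_0=0$, $Q_k=\omega_1+\dots+\omega_k$.

\begin{defn}
The charges satisfy $(A_1)$ if $\sup_n n^{-1/2}\bbE|Q_n|<\infty$ and, for some $\sigma\geq0$, the process $(n^{-1/2}Q_{[nt]})_{0\leq t\leq1}$ converges in law in the Skorohod space to $\sigma B$, where $B$ is a standard Brownian motion.
\end{defn}

A {\it cutting} of $(a,b]$ is a sequence of integers $a=t_0<t_1<\dots<t_p=b$. It has $p$ blocks, and its energy is $\sum_{i=1}^p(Q_{t_i}-Q_{t_{i-1}})^2$. Let $G(a,b)$ be the least energy of a cutting of $(a,b]$, with $G(a,a)=0$.

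\begin{defn}
The charges satisfy $(A_2)$ if, for some constant $c_0>0$, the random variable
$W=\sup_{n\geq1}\big(G(0,n)-c_0|Q_n|\big)^+$
is square integrable.
\end{defn}

Condition $(A_2)$ only rules out a bad effect of very large charges. It always holds for bounded charges (Section \ref{examples}). Let $W_n$ be the maximum of the first $n$ shifts of $W$. Then
\begin{equation}\label{move}
G(a,b)\leq c_0|Q_b-Q_a|+W_n\quad(0\leq a\leq b\leq n),\qquad \bbE W_n=o(\sqrt n).
\end{equation}
The last estimate follows from $\bbE W_n^2\leq x^2+n\bbE(W^2{\bf 1}_{\{W>x\}})$, valid for all $x$.

\section{Model and results}\label{res}

From now on the steps of $S$ are uniform on $\{0,1\}$. The monomers that share a site are consecutive. So $(S_1,\dots,S_n)$ defines a cutting of $(0,n]$ with energy $H_n$ and with $p=S_n-S_1+1$ blocks, and the $2^{n-1}$ cuttings are equally likely. We set
$$Z(a,b)=\sum_{a=t_0<\dots<t_p=b}\exp\Big(-\beta\sum_{i=1}^p(Q_{t_i}-Q_{t_{i-1}})^2\Big),\qquad Z(a,a)=1,\qquad Z_n=Z(0,n).$$
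Under the polymer measure $\bP_n^{\beta,\omega}$, a cutting has probability $e^{-\beta H_n}/Z_n$. Since $Z(a,c)\geq Z(a,b)Z(b,c)$, Kingman's theorem gives the excess free energy
\begin{equation}\label{king}
f(\beta)=\lim_{n\to\infty}\frac1n\log Z_n=\sup_{n\geq1}\frac1n\bbE\log Z_n\qquad\bbP\mbox{-a.s.}
\end{equation}
The free energy relative to the law of $S$ is $f(\beta)-\log2$. The freezing conjecture states that $f(\beta)=0$ for large $\beta$.

\begin{theo}\label{th1}
Assume $(A_1)$ and $(A_2)$. Then $f(\beta)>0$ for every $\beta>0$. Moreover, with $v=f(\beta)^2/16$, almost surely $\bP_n^{\beta,\omega}(S_n\leq vn)$ tends to $0$ exponentially fast.
\end{theo}

In the next two theorems the charges are independent and uniform on $\{-1,1\}$, so that $Q$ is the simple random walk. The letters $c$ and $C$ denote positive absolute constants, whose values may change from one occurrence to the next.

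\begin{theo}\label{th2}
For all large enough $\beta$,
$$e^{-C\beta^{2/3}}\leq f(\beta)\leq e^{-c\beta^{2/3}},$$
and almost surely
$$\lim_{n\to\infty}\bP_n^{\beta,\omega}\Big(e^{-C\beta^{2/3}}\leq \frac{S_n}{n}\leq e^{-c\beta^{2/3}}\Big)=1 .$$
\end{theo}

A {\it word} is a finite sequence of integers $\gamma=(\gamma_1,\dots,\gamma_u)$. Its length is $|\gamma|=u$ and its total variation is $V(\gamma)=\sum_{i<u}|\gamma_{i+1}-\gamma_i|$. Let $\LIS_n$ be the greatest length of a weakly increasing subsequence of $(Q_0,\dots,Q_n)$.

\begin{theo}\label{th3}
The following hold for all large enough $n$.
\begin{itemize}
\item[(i)] With probability at least $1-n^{-2}$, every subsequence $\gamma$ of $(Q_0,\dots,Q_n)$ satisfies
$$|\gamma|\leq C(\log n)^{3/2}\big(V(\gamma)+\sqrt n\big).$$
\item[(ii)] $\bbP\big(\LIS_n\geq c\sqrt n(\log n)^{3/2}\big)\geq1/4$.
\end{itemize}
In particular,
$$c\sqrt n(\log n)^{3/2}\leq\bbE\LIS_n\leq C\sqrt n(\log n)^{3/2}.$$
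\end{theo}

The last assertion follows from (i) and (ii), because an increasing subsequence has total variation at most $2Q_n^*$, where $Q_n^*=\max_{k\leq n}|Q_k|$.

\NB Applying (ii) in several disjoint time intervals shows that $\LIS_n/(\sqrt n(\log n)^{3/2})$ is tight in $(0,\infty)$. We do not prove that it converges in law, nor that $\beta^{-2/3}\log f(\beta)$ has a limit.

\section{Properties of the occupation times along moving levels}\label{time}

Cutting the chain at visits of $Q$ to a fixed level produces entropy at little cost. Changing the level costs an energy proportional to the distance travelled. This section gives two results on the local time that a moving level can collect.

A {\it schedule} ${\cal S}$ is a finite, possibly empty, family of pairs $(J_i,I_i)$. The $J_i$ are disjoint closed subintervals of $[0,1]$, listed in increasing order. The $I_i$ are nonempty bounded open intervals. All endpoints are rational. For $\kappa,\lambda>0$ and a c\`adl\`ag function $g$, put
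$$F_{\cal S}(g)=\sum_i\Big(\frac{\kappa}{|I_i|}\int_{J_i}{\bf 1}_{\{g(t)\in I_i\}}dt-\lambda\sup_{y\in I_i}|y|\Big).$$

\begin{pr}\label{brown}
For all $\kappa,\lambda>0$ and $\sigma\geq0$, almost surely $\sup_{\cal S}F_{\cal S}(\sigma B)=+\infty$.
\end{pr}

\noindent{\bf Proof:} If $\sigma=0$, take $J_1=[0,1]$ and $I_1=(-\varepsilon,\varepsilon)$ with $\varepsilon\to0$. Otherwise we may assume $\sigma=1$, after changing $\kappa$ and $\lambda$. For a positive excursion $e$ with local times $L^y(e)$, let
$$\varphi(e)=\sup_{y>0}\big(\kappa L^y(e)-\lambda y\big)^+ .$$
Choose $J_i$ inside an excursion interval and let $I_i$ shrink to a point $y$. This shows that $\sup_{\cal S}F_{\cal S}(B)\geq\sum_e\varphi(e)$, where the sum runs over the positive excursions completed before time $1$.

Let ${\bf n}$ be It\^o's measure (Revuz and Yor (1999), Chapter XII). Given that $e$ reaches $1$, the variable $L^1(e)$ is exponential, so ${\bf n}(\varphi>1)>0$. The map $e\mapsto x\,e(\cdot/x^2)$ multiplies $\varphi$ by $x$ and sends ${\bf n}$ to $x{\bf n}$. Hence ${\bf n}(\varphi>x)={\bf n}(\varphi>1)/x$, and $\int(\varphi\wedge1)\,d{\bf n}=\infty$. The Poisson sum of the $\varphi(e)$ is therefore infinite over every nondegenerate interval of local time, almost surely.\epreuve

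Now let $Q$ be a simple random walk with an arbitrary starting point. It {\it reads} a word $\gamma$ greedily, as follows. Extend $\gamma$ by repeating its last letter, and set
$$\ell_0=0,\qquad y_t=\gamma_{\ell_t+1},\qquad \ell_{t+1}=\ell_t+{\bf 1}_{\{Q_t=y_t\}}.$$
The {\it reading time} is the stopping time $T(\gamma)=\min\{t:\ell_t=|\gamma|\}$. The word is a subsequence of $(Q_0,\dots,Q_n)$ if and only if $T(\gamma)\leq n+1$. Reading from a later time is defined in the same way.

With $\sgn0=0$, we have $|Q_{t+1}-y_t|-|Q_t-y_t|=\sgn(Q_t-y_t)\omega_{t+1}+{\bf 1}_{\{Q_t=y_t\}}$. Summing gives the Tanaka formula
\begin{equation}\label{tanaka}
\Big|\,\ell_t-|Q_t-y_t|+|Q_0-y_0|+\sum_{s<t}\sgn(Q_s-y_s)\,\omega_{s+1}\Big|\leq V(\gamma).
\end{equation}
The next result says that two words enclosing a small area are read at nearly the same pace.

\begin{pr}\label{stab}
Let $R\geq1$. Let $\gamma,\gamma'$ be two words of length $u$ and of total variation at most $R$, with all their letters in one interval of length $R$. Put $A=\sum_i|\gamma_i-\gamma'_i|$. If $x\geq1$ and $h$ is an integer with $C(\sqrt{Ax}+Rx)\leq h\leq u$, then
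$$\bbP\big(T(\gamma'_1,\dots,\gamma'_{u-h})>T(\gamma)\big)\leq3e^{-x}.$$
\end{pr}

\noindent{\bf Proof:} Primes refer to the reading of $\gamma'$. Put
$$\chi_s=\sgn(Q_s-y'_s)-\sgn(Q_s-y_s),\qquad M_t=\sum_{s<t}\chi_s\,\omega_{s+1}.$$
By (\ref{tanaka}), $|\ell_t-\ell'_t-M_t|\leq4R$. Let $\tau$ be the minimum of $T(\gamma)$ and of the first time at which $|\ell_t-\ell'_t|\geq h$. On the event to be estimated, $|M_\tau|\geq h-4R\geq h/2$.

We bound the bracket of $M$. For $i\leq u$ let $D_i=\max\{|\gamma_i-\gamma'_j|:j\geq1,\ |j-i|\leq h\}$. Then $D_i\leq R$ and $\sum_iD_i\leq A+2hR$. If $D_i\geq1$, let $O_i$ be the number of times $s$ with $\ell_s=i-1$ and $|Q_s-\gamma_i|\leq D_i$. If $D_i=0$, let $O_i=0$. We have $|\chi_s|\leq2$, and $\chi_s=0$ unless $y_s\neq y'_s$ and $Q_s$ lies between these two levels. Thus
$$\sum_{s<\tau}\chi_s^2\leq4\sum_{i\leq u}O_i .$$

The $O_i$ are independent, by the strong Markov property. The Green function of the walk on the positive integers, killed at $0$, is $2\min(z,z')$. So from any starting point, the expected number of visits within distance $D_i$ of $\gamma_i$, up to the hitting time of $\gamma_i$, is at most $3R^2$. For $i\geq2$, the $i$-th period starts within distance $|\gamma_i-\gamma_{i-1}|+1$ of $\gamma_i$, whence $\bbE O_i\leq3D_i(|\gamma_i-\gamma_{i-1}|+1)$. Therefore
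$$\sum_i\bbE O_i\leq6R^2+3A+6hR .$$
Expanding $O_i^k$ as a sum over ordered times gives $\bbE O_i^k\leq k!\,(3R^2)^{k-1}\bbE O_i$. With $\mu=1/(6R^2)$ we get $\bbE e^{\mu O_i}\leq\exp(2\mu\bbE O_i)$. Hence, outside an event of probability $e^{-x}$,
$$\sum_{s<\tau}\chi_s^2\leq\Sigma:=72\,(A+hR+R^2x).$$

For every real $\theta$, the process $\exp(\theta M_t-\frac{\theta^2}2\sum_{s<t}\chi_s^2)$ is a supermartingale. So the probability that $|M_\tau|\geq h/2$ and $\sum_{s<\tau}\chi_s^2\leq\Sigma$ is at most $2\exp(-h^2/(8\Sigma))$. This is at most $2e^{-x}$ when the constant $C$ is large enough.\epreuve

\section{Examples}\label{examples}

To check $(A_2)$, suppose that $Q_n>0$ and let $\eta_1,\eta_2,\dots$ be the successive increments of the running maximum of $Q$. Let $p$ be the first index with $\eta_1+\dots+\eta_p\geq Q_n$. Cut at the first $p-1$ record times. The last block has its charge in $(0,\eta_p]$, so
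\begin{equation}\label{ladder}
G(0,n)-c_0Q_n\leq\sum_{i<p}(\eta_i^2-c_0\eta_i)+\eta_p^2 .
\end{equation}
The case $Q_n<0$ is symmetric, and $G(0,n)=0$ if $Q_n=0$.

\subsection{Example 1: bounded weakly dependent charges}
If $|\omega_i|\leq c_0$, then (\ref{ladder}) gives $W\leq c_0^2$. So only $(A_1)$ has to be checked. Extend $\omega$ to a two-sided sequence. By the martingale-coboundary decomposition (Hall and Heyde (1980), Chapter 5), $(A_1)$ holds as soon as
$$\sum_{k\geq1}\big\|\bbE(\omega_k\,|\,\omega_j,\ j\leq0)\big\|_2<\infty .$$
The $k$-th term is at most the coefficient $\theta_2(k)$ of Dedecker {\it et al.} (2007), and $\theta_2(k)\to0$ implies ergodicity. Theorem \ref{th1} thus applies to every bounded centered stationary sequence with $\sum_k\theta_2(k)<\infty$. This includes the bounded sequences in the class of Guillotin-Plantard and Prieur (2010), for which $\theta_2(k)=O(k^{-3/2})$. It also applies to centered functions of stationary irreducible finite Markov chains.

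\subsection{Example 2: independent unbounded charges}
Let the $\omega_i$ be independent, identically distributed, centered and nondegenerate, with moments of all orders. Gaussian charges are an instance. Donsker's theorem gives $(A_1)$. The $\eta_i$ are independent and identically distributed, with moments of all orders (Doney (1980)). Choose $c_0>\bbE\eta_1^2/\bbE\eta_1$, and likewise for the descending records. By Rosenthal's inequality of order $10$, for each fixed $p$ the right-hand side of (\ref{ladder}) exceeds $x\geq1$ with probability $O((p+x)^{-5})$. Summing over $p$ gives $\bbP(W>x)=O(x^{-4})$, hence $(A_2)$.

\section{Proofs of the theorems}\label{proofs}

We first prove Theorem \ref{th1}. We then deduce Theorem \ref{th2} from Theorem \ref{th3}, whose two parts are proved last.

\subsection{Proof of Theorem \ref{th1}}

Fix $\beta>0$ and take $\kappa=\log(1+e^{-\beta})$ and $\lambda=2\beta c_0$ in the definition of $F_{\cal S}$. Suppose that $Q$ visits an interval of length $1$ at $k$ times, the first being $a$ and the last $b$. Cutting at an arbitrary subset of the intermediate visits gives
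\begin{equation}\label{reward}
\log Z(a,b)\geq\kappa(k-2)-\beta .
\end{equation}

Let $g_n(t)=n^{-1/2}Q_{[nt]}$ and fix a schedule ${\cal S}$. The interval $\sqrt n\,I_i$ can be split into at most $\sqrt n|I_i|+1$ intervals of length at most $1$. One of them is visited by $Q$, at times in $nJ_i$, at least
$$\frac{\sqrt n}{|I_i|}\int_{J_i}{\bf 1}_{\{g_n(t)\in I_i\}}dt-C_{\cal S}$$
times, where $C_{\cal S}$ is a deterministic constant. Let $a_i$ and $b_i$ be the first and last of these visits; an index $i$ with no visit is dropped. We cut at all the $a_i$ and $b_i$. On $(a_i,b_i]$ we use (\ref{reward}). On the remaining intervals we use $\log Z\geq-\beta G$ and (\ref{move}). The increments of $Q$ over these remaining intervals have absolute values adding up to at most $|Q_n|+2\sqrt n\sum_i\sup_{I_i}|y|$. With a larger $C_{\cal S}$, which may depend on $\beta$, we obtain
$$\log Z_n\geq\sqrt n\,F_{\cal S}(g_n)-\beta c_0|Q_n|-C_{\cal S}(1+W_n).$$

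Enumerate the schedules, starting with the empty one, and let $F_j\geq0$ be the maximum of the first $j$ functionals. It is lower semicontinuous at continuous paths. So $(A_1)$ and (\ref{move}) give
$$\liminf_{n\to\infty}\frac{\bbE\log Z_n}{\sqrt n}\geq\bbE F_j(\sigma B)-\beta c_0\sup_n\frac{\bbE|Q_n|}{\sqrt n}.$$
By Proposition \ref{brown} and monotone convergence, the right-hand side tends to $+\infty$ with $j$. Hence $\bbE\log Z_n>0$ for some $n$, and $f(\beta)>0$ by (\ref{king}).

For $v\leq1/2$, there are at most $e^{2\sqrt v\,n}$ cuttings with at most $vn+1$ blocks, and each has weight at most $1$. Thus $\bP_n^{\beta,\omega}(S_n\leq vn)\leq e^{2\sqrt v\,n}/Z_n$. For $v=f(\beta)^2/16$ this decays exponentially.\epreuve

\subsection{Proof of Theorem \ref{th2}}

\noindent{\bf Lower bounds:} For $\pm1$ charges, $G(a,b)\leq|Q_b-Q_a|$. Take a longest weakly increasing subsequence of $(Q_0,\dots,Q_n)$. It uses at most $2Q_n^*+1$ levels. If it has $k$ terms at a given level, the first at time $a$ and the last at time $b$, then $Z(a,b)\geq2^{k-2}$. Joining these intervals to each other, and to the times $0$ and $n$, costs an energy of at most $5Q_n^*$. So for $\beta\geq1$,
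$$\log Z_n\geq(\log2)\LIS_n-C\beta Q_n^* .$$
By (\ref{king}) and Theorem \ref{th3} (ii), $f(\beta)\geq n^{-1/2}\big(c(\log n)^{3/2}-C\beta\big)$ for all large $n$. Taking $n=\lceil\exp(C'\beta^{2/3})\rceil$ with $C'$ large gives $f(\beta)\geq n^{-1/2}$. The lower bound on $S_n/n$ then follows from Theorem \ref{th1}.

\medskip
\noindent{\bf Upper bounds:} Let $Z'_n\geq Z_n$ be the partition function in which a cutting with $p$ blocks has the extra weight $2^p$. For ${\cal C}\subset\{1,\dots,n\}$ let $V({\cal C})$ be the total variation of $(Q_t)_{t\in{\cal C}}$, and set
$$\widehat Z_n=\sum_{{\cal C}\subset\{1,\dots,n\}}2^{|{\cal C}|}e^{-\beta V({\cal C})}\leq3^n .$$
The charges are integers, so the energy of a cutting is at least the total variation of $Q$ along it. Splitting time into windows of length $n$ bounds $Z'_L$ by a product of $\lceil L/n\rceil$ independent copies of $\widehat Z_n$. Hence
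\begin{equation}\label{fprime}
f':=\limsup_{L\to\infty}\frac1L\log Z'_L\leq\frac1n\bbE\log\widehat Z_n\qquad\mbox{a.s.}
\end{equation}

A nonempty set ${\cal C}$ with $V({\cal C})=V$ consists of at most $V+1$ runs, on each of which $Q$ is constant. There are at most $2n^{2V+2}$ choices for the first and last times of these runs. Given these times, ${\cal C}$ is contained in the set $\overline{\cal C}$ obtained by adding to each run all the intermediate visits to its level. Moreover $V(\overline{\cal C})=V$. On the event of Theorem \ref{th3} (i), we thus have
$$\widehat Z_n\leq1+\sum_{V\geq0}2n^{2V+2}\,e^{-\beta V}\,3^{C(\log n)^{3/2}(V+\sqrt n)} .$$
Take $n=\lfloor\exp(c'\beta^{2/3})\rfloor$ with $c'$ small. For large $\beta$ the series is geometric with ratio at most $1/2$. Therefore $\bbE\log\widehat Z_n\leq C\sqrt n(\log n)^{3/2}$, and (\ref{fprime}) gives $f(\beta)\leq f'\leq e^{-c\beta^{2/3}}$.

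Finally $S_L\leq p$, so $\bP_L^{\beta,\omega}(S_L\geq vL)\leq2^{-vL}Z'_L/Z_L$. This tends to $0$ for $v=2e^{-c\beta^{2/3}}$.\epreuve

\subsection{Proof of Theorem \ref{th3} (i)}

We replace a long subsequence by coarser and coarser polygonal words that are still subsequences. Few letters are lost on the way, while the last word is too simple to be long.

Let $M_1,M_2$ be large integers, to be fixed at the end. The constants $C$ do not depend on them. Let $m$ be a power of $2$ with $M_1\log n\leq m^2<4M_1\log n$, and let $K=M_2m^3$. Let $N$ be a power of $2$ in $[\sqrt n,12n]$, and define $J$ by $2^J=N/m$. For large $n$, $J\leq2\log n$. We shall prove that, with probability at least $1-n^{-2}$, for all such $N$,
\begin{equation}\label{goal}
\mbox{no subsequence $\gamma$ of $(Q_0,\dots,Q_n)$ has $|\gamma|=KN/2$ and $4V(\gamma)+2\leq N$.}
\end{equation}
This implies (i). Indeed, any subsequence has $V(\gamma)\leq n$, deleting letters does not increase $V$, and we can take for $N$ the least power of $2$ that is at least $4V(\gamma)+2+\sqrt n$.

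\medskip
\noindent{\bf Polygons:} Consider vertices $(U_j,y_j)$, where $0=U_0\leq U_1\leq\dots$ are integers and the $y_j$ are real. Their {\it profile} is
$$\phi=y_0+\sum_j(y_j-y_{j-1})\psi_j ,$$
where $\psi_j$ is the left-continuous distribution function of the uniform law on $[U_{j-1},U_j]$. Their word has the letters $\lfloor\phi(i)\rfloor$, for $i$ from $1$ to the last $U_j$. We use three elementary facts.
\begin{itemize}
\item[(a)] Erasing a vertex changes $\phi$, in $\mathbb L^1$ norm, by the area of the triangle that it forms with its two neighbours.
\item[(b)] Moving each $U_j$ by at most $\eta$ changes $\phi$, in $\mathbb L^1$ norm, by at most $\eta\sum_j|y_j-y_{j-1}|$.
\item[(c)] Moving each $y_j$ by at most $\eta$ changes $\phi$ by at most $\eta$ at every point.
\end{itemize}

For $0\leq k\leq J$ write $r=2^k$. A {\it $k$-polygon} is given by an integer $z\in[-n,n]$ and by $N/r$ pairs $(a_j,b_j)\in m^{-1}\bbZ^2$ with $0\leq a_j\leq2$ and $|b_j|\leq2$. Its vertices are
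$$U_j=Kr(a_1+\dots+a_j),\qquad y_j=z+r(b_1+\dots+b_j).$$

\medskip
\noindent{\bf Coarsening:} Let $P$ be a $k$-polygon with $k<J$, and put $w=2Kr/m$. Keep only the even vertices. Round $U_{2j}$ down to a point $\widehat U_j$ of $w\bbZ$, and round $y_{2j}$ down to $z+(2r/m)\bbZ$.

Split $P$ into $N/(2mr)$ {\it groups} of $2m$ consecutive segments. Each group corresponds to $m$ coarse segments. Let $Q$ read the word of $P$ from time $0$, and let $\tau_i$ be the time at which it has read the first $i$ groups, with $\tau_0=0$.

Consider the $i$-th group and number its coarse vertices from $0$ to $m$. For a multiple $h$ of $w$ in $[0,\widehat U_m-\widehat U_0]$, {\it shortening by $h$} means replacing each $\widehat U_j$ by $\min(\widehat U_j,\widehat U_m-h)$. Let $h_i$ be the least $h$ for which the word of the shortened coarse group, read from time $\tau_{i-1}$, is finished by time $\tau_i$. It exists, since the largest $h$ gives the empty word.

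The concatenation of the shortened coarse groups is called the {\it coarsening} of $P$. Its word is read no later than the word of $P$. Put $h(P)=\sum_ih_i$ and
$${\cal A}(P)=KN\Big(\frac1{m^2}+\frac1{mr}\Big)+\frac{Kr}m\sum_j\big(|a_{2j}-a_{2j-1}|+|b_{2j}-b_{2j-1}|\big).$$

\begin{lem}\label{deficit}
For every $k<J$ and every $k$-polygon $P$,
$$\bbE\exp\Big(\frac{h(P)-C{\cal A}(P)}{Cmr}\Big)\leq\exp\Big(\frac{CN}{mr}\Big).$$
\end{lem}

\noindent{\bf Proof:} Fix the $i$-th group. Its word $\gamma$ has length $u\leq4mKr$. Put
$$A_i=Kr^2\Big(1+\sum_j\big(|a_{2j}-a_{2j-1}|+|b_{2j}-b_{2j-1}|\big)\Big)+Kmr,$$
where the sum runs over the $m$ pairs of segments of the group. Take an admissible $h\geq w$. The coarse group shortened by $h$ has $u'\leq u+w/2-h\leq u-h/2$ letters. Translate both groups so that their first abscissa is $0$. Let $\phi$ and $\phi'$ be their profiles, and let $\gamma'=(\lfloor\phi'(l)\rfloor)_{1\leq l\leq u}$. The first $u'$ letters of $\gamma'$ form the word of the shortened group. The words $\gamma$ and $\gamma'$ satisfy the assumptions of Proposition \ref{stab} with $R=Cmr$.

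The triangle at the vertex $2j-1$ has area
$$\tfrac12Kr^2|a_{2j-1}b_{2j}-a_{2j}b_{2j-1}|\leq Kr^2\big(|a_{2j}-a_{2j-1}|+|b_{2j}-b_{2j-1}|\big).$$
The even vertices move by at most $w+h$ horizontally and at most $r/m$ vertically. Passing from the profiles to their integer parts at integer points costs at most $2u+CR$. So (a), (b) and (c) give
$$\sum_{l\leq u}|\gamma_l-\gamma'_l|\leq C(A_i+hR).$$
Apply Proposition \ref{stab} at the stopping time $\tau_{i-1}$, with $u-u'$ in the role of $h$. If $x\geq1$ and $h\geq C(\sqrt{A_ix}+Rx)$, then the conditional probability of $\{h_i>h\}$ given the past is at most $3e^{-x}$. This bound is trivial when $h$ is larger than all admissible values.

Now $\sqrt{A_ix}\leq A_i/R+Rx$ and $w\leq CA_i/R$. Hence, given the past at time $\tau_{i-1}$,
$$h_i\leq C\Big(\frac{A_i}{mr}+mr\,x\Big)$$
with probability at least $1-3e^{-x}$, for each $x\geq1$. So $(h_i-CA_i/(mr))/(2Cmr)$ has a bounded conditional exponential moment. The variable $h_i$ is determined by the walk up to time $\tau_i$, and $\sum_iA_i/(mr)\leq{\cal A}(P)$. Successive conditioning proves the lemma.\epreuve

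\noindent{\bf The union bound:} We define weights $p_k(P)>0$ on the $k$-polygons, with total mass at most $1$. Since $m\log m=o(\log n)$, there are at most $n^2$ $J$-polygons, and we set $p_J=n^{-2}$. For $k<J$, we set
$$p_k(P)=\sum_{P'}p_{k+1}(P')\prod_{j=1}^{N/r}\frac19\exp\Big(-m|a_j-a'_{\lceil j/2\rceil}|-m|b_j-b'_{\lceil j/2\rceil}|\Big),$$
where $P'$ runs over the $(k+1)$-polygons with the same $z$ as $P$. The mass is at most $1$ because $\sum_{l\in\bbZ}e^{-|l|}<3$.

By Lemma \ref{deficit} and Markov's inequality, for given $N$ and $k$, outside an event of probability $n^{-3}$ all $k$-polygons satisfy
\begin{equation}\label{union}
h(P)\leq C{\cal A}(P)+CN+Cmr\Big(\log\frac1{p_k(P)}+\log n\Big).
\end{equation}

The word of a $J$-polygon has total variation at most $3N$. Suppose that it has at least $KN/4$ letters and is read by time $n+1$. Then (\ref{tanaka}) gives
$$\frac{KN}4\leq6N+|Q_{n+1}|+\Big|\sum_{s\leq n}\sgn(Q_s-y_s)\,\omega_{s+1}\Big| .$$
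Since $N\geq\sqrt n$, one of the last two terms exceeds $\sqrt n\log n$ when $n$ is large. By Azuma's inequality this has probability at most $4\exp(-(\log n)^2/4)$.

There are $O((\log n)^2)$ pairs $(N,k)$. So with probability at least $1-n^{-2}$, (\ref{union}) holds for all $N$, $k$ and $P$, and no $J$-polygon with at least $KN/4$ letters is read by time $n+1$. We work on this event.

\medskip
\noindent{\bf End of the proof:} Suppose that $\gamma$ contradicts (\ref{goal}). Draw it as a staircase made of $V(\gamma)$ vertical unit segments, which carry no letter, and of horizontal segments, which carry at most $K$ letters each. At most $2V(\gamma)+1+N/2\leq N$ segments are needed, and we add trivial segments to get exactly $N$. Round each number of letters down to a multiple of $K/m$. This gives a $0$-polygon $P_0$ with $a_j\leq1$ and $|b_j|\leq1$. It has at least $KN/2-KN/m$ letters and is read by time $n+1$. Let $P_{k+1}$ be the coarsening of $P_k$, and write $(a^k_j,b^k_j)$ for the coefficients of $P_k$.

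We compare these coefficients with unrounded ones. Start from $(\tilde a^0_j,\tilde b^0_j)=(a^0_j,b^0_j)$ and set
$$\tilde a^{k+1}_j=\frac{\tilde a^k_{2j-1}+\tilde a^k_{2j}}2-\frac{h^k_j}{2Kr},\qquad\tilde b^{k+1}_j=\frac{\tilde b^k_{2j-1}+\tilde b^k_{2j}}2,$$
where $h^k_j\geq0$ is the number of letters that the shortening removes from the $j$-th coarse segment. Passing from $P_k$ to $P_{k+1}$, the rounding lowers the coordinates of a vertex by at most $Kr/m$ and $r/m$. By induction on $k$, for every $j$,
\begin{equation}\label{round}
0\leq\sum_{i\leq j}(\tilde a^k_i-a^k_i)\leq\frac1m,\qquad0\leq\sum_{i\leq j}(\tilde b^k_i-b^k_i)\leq\frac1m .
\end{equation}
Thus $|\tilde a^k_j-a^k_j|$ and $|\tilde b^k_j-b^k_j|$ are at most $1/m$. Since $\tilde a^k_j\leq1$, $|\tilde b^k_j|\leq1$ and $a^k_j\geq0$, each $P_k$ is indeed a $k$-polygon, and $\tilde a^k_j\geq-1$.

Let $e_k\in[0,5]$ be the average over $j$ of $(1+\tilde a^k_j)^2+(\tilde b^k_j)^2$. If $-1\leq a\leq(a_1+a_2)/2$, then
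$$(1+a_1)^2+(1+a_2)^2-2(1+a)^2\geq(a_1-a)^2+(a_2-a)^2 .$$
So $e_k-e_{k+1}$ is at least the average over $j$ of $(\tilde a^k_j-\tilde a^{k+1}_{\lceil j/2\rceil})^2+(\tilde b^k_j-\tilde b^{k+1}_{\lceil j/2\rceil})^2$. Let ${\cal D}_k$ be the average over $j$ of $|a^k_j-a^{k+1}_{\lceil j/2\rceil}|+|b^k_j-b^{k+1}_{\lceil j/2\rceil}|$. By the Cauchy-Schwarz inequality,
\begin{equation}\label{square}
\sum_{k<J}{\cal D}_k\leq\sqrt{10J}+\frac{4J}m\leq\frac{Cm}{\sqrt{M_1}} .
\end{equation}

The definitions of ${\cal A}$ and $p_k$ give
$${\cal A}(P_k)\leq KN\Big(\frac1{m^2}+\frac1{m2^k}+\frac{{\cal D}_k}m\Big),\qquad
\log\frac1{p_k(P_k)}\leq2\log n+\sum_{i=k}^{J-1}\frac N{2^i}(\log9+m{\cal D}_i).$$
We insert these bounds in (\ref{union}) and sum over $k$. Using (\ref{square}) and $J\leq2\log n\leq2m^2/M_1$, we get
$$\sum_{k<J}h(P_k)\leq CKN\Big(\frac1{\sqrt{M_1}}+\frac1m\Big)+CNm^3=CKN\Big(\frac1{\sqrt{M_1}}+\frac1m+\frac1{M_2}\Big).$$
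We fix $M_1$ and $M_2$ so that this is at most $KN/8$ for large $n$. By (\ref{round}), $P_J$ has at least
$$\frac{KN}2-\frac{KN}m-\frac{KN}8-\frac{KN}{m^2}\geq\frac{KN}4$$
letters. It is read by time $n+1$, which is a contradiction.\epreuve

\subsection{Proof of Theorem \ref{th3} (ii)}\label{lower}

\noindent{\bf Reduction to a controlled branching process:} We use the branching structure of upcrossings, due to Harris (1952). For $y\geq1$, the {\it individuals of generation $y$} are the times $t$ with $Q_{t-1}=y-1$ and $Q_t=y$, numbered in increasing order. The children of such a time $t$ are the individuals of generation $y+1$ between $t$ and the next visit to $y-1$. Let $\zeta_{y,i}$ be the number of children of the $i$-th individual of generation $y$. These variables are independent, with law $(2^{-k-1})_{k\geq0}$, mean $1$ and variance $2$. We add an independent row $y=0$ and put $\Phi_y(u)=\zeta_{y,1}+\dots+\zeta_{y,u}$.

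A {\it control of length $r$} is a sequence of nonnegative integers $l_0,\dots,l_{r-1}$. It may depend on all the rows $0,\dots,r-1$ of $\zeta$, and on independent auxiliary variables. It defines a population
$$u_0=0,\qquad u_{y+1}=\Phi_y(u_y)+l_y .$$
We call $u_r$ its {\it output} and $\sum_yl_y$ its {\it total}.

In generation $y+1$, select the $l_y$ individuals numbered $\Phi_y(u_y)+1,\dots,u_{y+1}$. Let $\theta_y$ be the individual number $u_y+1$ of generation $y$, with $\theta_0=0$. The individuals of generation $y+1$ with number larger than $\Phi_y(u_y)$ come after $\theta_y$. Hence $\theta_y<\theta_{y+1}$, and the individuals selected in generation $y+1$ lie between these two times. Therefore
\begin{equation}\label{lis}
\LIS_{\theta_r}\geq l_0+\dots+l_{r-1}.
\end{equation}
So we need a control with a large total and a small output.

A control of length $r$ can be applied from generation $a$ on, on top of an existing population $u_a$. To do so, let $w_a=u_a$ and $w_{y+1}=\Phi_y(w_y)$, and compute the control from the array $\zeta'_{y,i}=\zeta_{a+y,\,w_{a+y}+i}$. This array has the law of $\zeta$ and is independent of the past. The population at generation $a+r$ is then $w_{a+r}$ plus the output of the control in $\zeta'$.

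Let $\Gamma_r(v)$ be the output of the constant control $l_y=v$. It has mean $vr$. We say that $(r,v,\rho,d)$ is {\it feasible} if some control of length $r$ has total at least $\rho r$ almost surely, and an output $u_r$ with
$$\bbE\big(u_r-\Gamma_r(v)\big)=0,\qquad\bbE\big(u_r-\Gamma_r(v)\big)^2\leq73\,dr^2 .$$
The constant control shows that $(r,v,v,d)$ is always feasible.

\begin{lem}\label{gain}
There exist $c_1\in(0,1/4]$ and an even integer $q$ with the following property. Let $v\geq d\geq1$ be integers. If $(r,v+d,\rho_+,2d)$ and $(r,v-d,\rho_-,2d)$ are feasible, then so is
$$\Big(qr,\ v-\lfloor c_1\sqrt d\rfloor,\ \frac{\rho_++\rho_-}2,\ d\Big).$$
\end{lem}

We complete the proof of the theorem before proving this lemma. Fix $j\geq1$. Put $d_*=\lceil c_1^{-2}\rceil\geq16$ and $\alpha_0=10d_*^2$, and define
$$d_i=\max\Big(d_*,\Big\lfloor\frac{\alpha_i}{8\sqrt j}\Big\rfloor\Big),\qquad\alpha_{i+1}=\alpha_i+\lfloor c_1\sqrt{d_i}\rfloor .$$
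Then $d_i\leq\alpha_i/2$, $\alpha_i+1\leq\alpha_{i+1}\leq\frac32\alpha_i$ and $d_{i+1}\leq2d_i$. Moreover $\alpha_{i+1}-\alpha_i\geq\frac{c_1}8j^{-1/4}\sqrt{\alpha_i}$. So $\sqrt{\alpha_{i+1}}-\sqrt{\alpha_i}\geq\frac{c_1}{24}j^{-1/4}$, and
\begin{equation}\label{alpha}
\alpha_j\geq c\,j^{3/2}.
\end{equation}

Let $\epsilon_0,\epsilon_1,\dots$ be independent uniform signs. Put $Y_i=\alpha_i+\sum_{k<i}\epsilon_kd_k$. Let $\tau$ be the minimum of $j$ and of the first $i$ with $Y_i<\alpha_i/2$. For $i<\tau$ we have $Y_i\geq d_i$, and so $Y_\tau\geq0$. We claim that, for every choice of the signs and every $i\leq\tau$,
$$\Big(q^{j-i},\ Y_i,\ \bbE(Y_\tau\,|\,\epsilon_0,\dots,\epsilon_{i-1}),\ d_i\Big)\quad\mbox{is feasible.}$$
For $i=\tau$ the constant control works. For $i<\tau$ the claim follows by downward induction on $i$, from Lemma \ref{gain} with $v=Y_i+\lfloor c_1\sqrt{d_i}\rfloor$ and $d=d_i$.

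By the H\'ajek-R\'enyi inequality,
$$\bbP(\tau<j)\leq4\sum_{i=1}^j\frac{d_{i-1}^2}{\alpha_i^2}\leq\frac{4d_*^2}{\alpha_0}+\frac1{16}\leq\frac12 .$$
Hence $\bbE Y_\tau=\bbE\alpha_\tau\geq\alpha_j/2$. Take $i=0$ in the claim and write $x=q^j$. By (\ref{alpha}), there is a control of length $x$ with total at least $cj^{3/2}x$ and with mean output $\alpha_0x$.

With probability at least $1/2$ its output is at most $2\alpha_0x$. In that case $\theta_x$ is no later than the individual number $2\alpha_0x+1$ of generation $x$. This individual has the law of the hitting time of the level $(1+4\alpha_0)x$, so it is at most $Cx^2$ with probability at least $3/4$. By (\ref{lis}),
$$\bbP\big(\LIS_{Cx^2}\geq cj^{3/2}x\big)\geq1/4 .$$
Given $n$, we choose the largest $j$ with $Cq^{2j}\leq n$. This proves (ii).

\medskip
\noindent{\bf Proof of Lemma \ref{gain}:} Put $x=qr$ and $v'=v-\lfloor c_1\sqrt d\rfloor$. Split the generations into $q$ blocks of length $r$. We build three populations from the same array.
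\begin{itemize}
\item $u^+$ applies the control given for $v+d$ on each of the first $q/2$ blocks, and the control given for $v-d$ on each of the others.
\item $u^-$ applies the same controls with the two halves exchanged.
\item $u^0$ applies the constant control $v'$.
\end{itemize}
The first two have total at least $x(\rho_++\rho_-)/2$.

The controls look ahead inside a block, so we introduce adapted versions $\tilde u^\pm$. They agree with $u^\pm$ at the multiples of $r$. Inside a block they follow the constant control, $v+d$ or $v-d$, attached to this block. At the end of the block they jump to the value of $u^\pm$. By feasibility, given the past at the start of the block, this jump is centered and has variance at most $146\,dr^2$.

Let $D_y$ be the difference between any two of $\tilde u^+$, $\tilde u^-$ and $u^0$. Then
$$D_y=T_y+M_y+E_y ,$$
with the following notation. The term $T_y$ is the deterministic sum of the differences between the constant controls, and $|T_y|\leq2dx$. The term $E_y$ collects the jumps. It is centered, and
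$$\|E_y\|_2\leq\eta\sqrt d\,x,\qquad\eta=\sqrt{584/q}.$$
We shall choose $q$ so that $\eta\leq1$. Finally $M$ is a martingale. Given the past, $M_{y+1}-M_y$ is, up to its sign, a sum of $|D_y|$ independent copies of $\zeta_{0,1}-1$. So its conditional variance is $2|D_y|$, and its conditional fourth moment is at most $CD_y^2$.

The number $\delta=\max_{y\leq x}\|D_y\|_2$ is finite, and
$$\delta\leq2dx+\sqrt{2x\delta}+\sqrt d\,x\leq4dx+\delta/2 .$$
Thus $\delta\leq8dx$. Using the martingale Rosenthal inequality for the fourth moment, we get
\begin{equation}\label{mom}
\bbE M_x^2\leq16\,dx^2,\qquad\bbE M_x^4\leq Cx^2\delta^2\leq Cd^2x^4 ,
\end{equation}
where $C$ depends neither on $q$ nor on $c_1$.

For the pair $(\tilde u^+,\tilde u^-)$ we have $T_y=2d\min(y,x-y)$. Hence
$$\bbE M_x^2=2\sum_{y<x}\bbE|D_y|\geq2\sum_{y<x}T_y=dx^2 .$$
H\"older's inequality and (\ref{mom}) give
$$\bbE|M_x|\geq\frac{(\bbE M_x^2)^{3/2}}{(\bbE M_x^4)^{1/2}}\geq4c_1\sqrt d\,x$$
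for an absolute constant $c_1\in(0,1/4]$, which we now fix. We then fix an even $q$ with $\eta\leq2c_1$. Since $T_x=0$, we obtain $\bbE|u^+_x-u^-_x|\geq2c_1\sqrt d\,x$. Both outputs have mean $vx$, so
\begin{equation}\label{min}
\bbE\min(u^+_x,u^-_x)=vx-\tfrac12\bbE|u^+_x-u^-_x|\leq v'x .
\end{equation}

For the pairs $(\tilde u^\pm,u^0)$ we have $|T_x|\leq\sqrt d\,x$, so $\|u^\pm_x-u^0_x\|_2\leq6\sqrt d\,x$ by (\ref{mom}). Therefore
$$\bbE\big(\min(u^+_x,u^-_x)-\Gamma_x(v')\big)^2\leq72\,dx^2 .$$
The new control is whichever of the two has the smaller output. We add to its last term an independent nonnegative integer, taking at most two consecutive values, chosen so that the mean output is exactly $v'x$. This is possible by (\ref{min}). It does not decrease the total, and it adds at most $1/4$ to the variance of the difference with $\Gamma_x(v')$. That difference is now centered, with second moment at most $73\,dx^2$.\epreuve

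\end{document}
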